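# Modular inverses from short intervals: the sharp threshold, and Walfisz's error terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the residues $a\bar n \pmod p$, $1\le n\le N$, are uniformly distributed, uniformly in $a\not\equiv0$, if and only if $\log N/\log\log p\to\infty$. Uniform distribution was previously known only for $\log N\ge(\log p)^{2/3+o(1)}$. Our estimate holds for every modulus, with multiplicative coefficients, and also for the real phases $T/n$. As a consequence, the error terms for $\sum_{n\le x}\varphi(n)$, for $\sum_{n\le x}\sigma(n)$, and for the number of lattice points in a four-dimensional ball of radius $\sqrt x$ are all $O(x(\log\log x)^3)$. The best previous bounds, going back to Walfisz, had the form $x(\log x)^{2/3+o(1)}$. The proof is elementary and rests on the larger sieve.

## 1. Introduction

Write $\mathbf e(t)=\exp(2\pi it)$ and $\psi(t)=\{t\}-\frac12$. Let $\bar n$ denote the inverse of $n$ to the modulus in use. The letters $p,q,r$ denote primes. Implied constants are absolute unless indicated otherwise.

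### 1.1. Previous results

**Short Kloosterman sums.** For $1\le N<p$ and $p\nmid a$, put
$$S_p(a,N)=\sum_{n\le N}\mathbf e(a\bar n/p).$$
Weil's bound gives cancellation for $N\ge p^{1/2+\varepsilon}$. Karatsuba [9] introduced a method for much shorter sums, which was developed by Korolev [10]. Bourgain and Garaev [2] proved
$$S_p(a,N)\ll N\,\frac{\log p\,(\log\log p)^3}{(\log N)^{3/2}} .$$
For a general modulus $c$ and $N>c^{\varepsilon}$ they saved a factor $(\log c)^{1/2-o(1)}$ [3]. Korolev has given several refinements [11, 12]. For example, [13, §3] records the bound $ND^{-1}\log D$ with
$$D=\frac{\log N}{(\log p)^{2/3}(\log\log p)^{1/3}}.$$
See [5, §1.1] for a caveat about the refinements of the power of $\log\log p$. All these estimates are trivial for $\log N\le(\log p)^{2/3}$.

In the other direction, Garaev and Shparlinski [5] asked for the largest $N$ for which $\bar1,\dots,\bar N$ can fail to be uniformly distributed. They showed that, for every fixed $A>1$, failure occurs for suitable primes with $(\log p)^A\asymp N$. The range between $(\log p)^A$ and $\exp((\log p)^{2/3})$ was left open.

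**Walfisz's error terms.** The real analogue of $S_p(a,N)$ is $\sum_{n\le N}\mathbf e(T/n)$. Here Vinogradov's method stops at the same place, $\log N\approx(\log T)^{2/3}$. This sum governs three classical error terms:
$$E_\varphi(x)=\sum_{n\le x}\varphi(n)-\frac{3}{\pi^2}x^2,\qquad E_\sigma(x)=\sum_{n\le x}\sigma(n)-\frac{\pi^2}{12}x^2,$$
$$P_4(x)=\#\{v\in\mathbb Z^4:|v|^2\le x\}-\frac{\pi^2}{2}x^2 .$$
The best known bounds are
$$E_\sigma(x),\ P_4(x)\ll x(\log x)^{2/3},\qquad E_\varphi(x)\ll x(\log x)^{2/3}(\log\log x)^{1/3}.$$
The first two are due to Walfisz (see [19] and [8]). The third is Liu's refinement [15] of Walfisz's bound, which had $4/3$ in place of $1/3$. See also [17, 1].

Both $E_\sigma$ and $P_4$ are $\Omega(x\log\log x)$, because they have jumps of that size. Montgomery [16] proved $E_\varphi(x)=\Omega_\pm(x\sqrt{\log\log x})$ and conjectured $E_\varphi(x)\ll x\log\log x$.

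### 1.2. New results

Let $T\ge16$ and $1\le N\le T$. We treat two settings together.

* **(K)** $T=c$ is an integer, $(a,c)=1$, $\theta(n)=a\bar n/c$ for $(n,c)=1$, and $V=N$.
* **(R)** $T$ is real, $c=1$, $\theta(n)=T/n$, and $V=\min(N,T/N)$.

**Theorem 1.** *In either setting, put $u=\log V/\log\log T$. Let $f$ be multiplicative with $|f|\le1$, let $\xi\in\mathbb R$, and let $g:\mathbb R/\mathbb Z\to\mathbb C$ have mean zero and total variation at most $1$. Then*
$$\sum_{\substack{n\le N\\(n,c)=1}}f(n)\,\mathbf e(\xi n)\,g(\theta(n))\ll N\,\frac{\log(2+u)}{1+u}.$$

In particular, for every modulus $c\ge16$, all $a,b$ with $(a,c)=1$, and $2\le N\le c$,
$$\sum_{\substack{n\le N\\(n,c)=1}}f(n)\,\mathbf e\Big(\frac{a\bar n+bn}{c}\Big)\ll N\,\frac{(\log\log c)^2}{\log N}.$$
For general $f$ this is optimal up to the factor $(\log\log c)^2$. Indeed, if $c>N$ is prime, a suitable choice of $f$ on the primes in $(N/2,N]$ makes the sum $\gg N/\log N$.

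Theorem 1 gives the exact threshold for uniform distribution. Let
$$\operatorname{Disc}_p(a,N)=\sup_J\Big|\frac1N\#\{n\le N:a\bar n/p\in J\}-|J|\Big|,$$
where $J$ runs over the arcs of $\mathbb R/\mathbb Z$.

**Theorem 2.** *Let $p\to\infty$ along any sequence of primes, and let $N=N(p)$ be integers with $1\le N<p$. The following are equivalent:*

1. $\log N/\log\log p\to\infty$;
2. $\max_{p\nmid a}\operatorname{Disc}_p(a,N)\to0$;
3. $\max_{p\nmid a}|S_p(a,N)|=o(N)$.

Taking $a=1$, we see that the polylogarithmic range of non-uniformity found by Garaev and Shparlinski is best possible.

**Theorem 3.** *For $x\ge16$ and every multiplicative $f$ with $|f|\le1$,*
$$\sum_{n\le x}\frac{f(n)}n\,\psi\Big(\frac xn\Big)\ll(\log\log x)^3 .$$
*Consequently*
$$E_\varphi(x),\ E_\sigma(x),\ P_4(x)\ll x(\log\log x)^3 .$$

By the $\Omega$-results above, these three bounds are best possible apart from the exponent of $\log\log x$. We do not reach the exponent $1$ conjectured by Montgomery. The saving in Theorem 1 is at most logarithmic, so it does not supersede the estimates of Weil and Vinogradov in ranges where those save more.

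### 1.3. The method

Consider (R). Write a typical $n$ as $mqd$, where $q$ is a prime exceeding a large power of $\log T$ and $d$ is a product of a few smaller primes. We let each prime factor of $d$ vary only in a very short block of consecutive primes. All the resulting $d$ then divide a single integer $M\le V^{1/10}$, and
$$\frac{T}{mqd}=\frac Md\cdot\frac{Z_m+x_m}{q},\qquad Z_m=\Big\lfloor\frac T{mM}\Big\rfloor,\quad x_m=\Big\{\frac T{mM}\Big\}.$$
Since $M$ is small, we can essentially fix $x_m$ by splitting the values of $m$ into classes. The sum over $d$ then depends only on $Z_m\bmod q$.

A moment computation shows that this sum cancels unless $Z_m$ lies in a very small proportion of the residue classes modulo $q$, smaller than a large negative power of $\log T$. The larger sieve shows that integers in $[0,T]$ cannot concentrate on so few classes for many $q$. Only moments of order $O(\log\log T)$ are needed, whereas the earlier methods need moments of order at least $\log T/\log N$.

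The ingredients have the following sources. Lemma 4 is a form of Gallagher's larger sieve [4]. Lemma 5(a) is Karatsuba's argument for counting relations between reciprocals [9], which Bourgain and Garaev [3] applied to products of primes. Extracting several prime factors from a typical integer follows [2, 3, 10]. A common multiple of many denominators is used in [5] to obtain lower bounds, and our proof of (3)$\Rightarrow$(1) in Theorem 2 adapts that construction.

Besides standard estimates for primes and Dickman's theorem on smooth numbers [18], we quote only the Erdős–Turán and Koksma inequalities and the upper bound sieve [7, Theorem 2.2]. The last is used in the form
$$\#\{n\le X:\ n\text{ has no prime factor in }(y_1,y_2]\}\ll X\,\frac{\log y_1}{\log y_2}\qquad(2\le y_1\le y_2\le X).\tag{1}$$

## 2. Three lemmas

**Lemma 4.** *Let $Q\ge3$. For each $q$ in some set of primes in $(Q,2Q]$, let $E_q\subseteq\mathbb Z/q\mathbb Z$. Let $Z_1,\dots,Z_n$ be integers in $[0,T]$, with no value occurring more than $\mu$ times. Then*
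$$\#\{(i,q):Z_i\bmod q\in E_q\}\le\Big(\sum_q|E_q|\Big)^{1/2}\big(n^2\log T+Q\mu n\big)^{1/2}.$$

*Proof.* Let $n(q,b)=\#\{i:Z_i\equiv b\pmod q\}$. The left side equals $\sum_q\sum_{b\in E_q}n(q,b)$. By Cauchy–Schwarz it suffices to bound
$$\sum_q\sum_{b\bmod q}n(q,b)^2=\sum_{i,i'}\#\{q:q\mid Z_i-Z_{i'}\}.$$
A pair with $Z_i\ne Z_{i'}$ contributes at most $\log T$. There are at most $\mu n$ other pairs, and each contributes at most $Q$. ∎

**Lemma 5.** *Let $B_1,\dots,B_j$ be nonempty sets of primes, of sizes $l_1,\dots,l_j$, with $\max B_i<\min B_{i+1}$. Choose $d_1,\dots,d_{2s}$ independently and uniformly from the product set $B_1\cdots B_j$. Let $\mathcal E_s$ be the probability that*
$$\frac1{d_1}+\dots+\frac1{d_s}=\frac1{d_{s+1}}+\dots+\frac1{d_{2s}}.\tag{2}$$
*Then:*

(a) $\displaystyle\mathcal E_s\le\prod_{i=1}^j(3s/l_i)^s$;

(b) $\displaystyle\mathcal E_s\le l_1^{-k}+\prod_{i=2}^j(3k/l_i)^s$ *for every integer $1\le k\le s$.*

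*Proof.* Let $\omega_i$ be the number of distinct primes of $B_i$ dividing $d_1\cdots d_{2s}$. The $\omega_i$ are independent. For $1\le k\le s$ we have
$$\mathbb P(\omega_i\le k)\le(3k/l_i)^s.\tag{3}$$
This is trivial if $k\ge l_i$. Otherwise the probability is at most
$$\binom{l_i}{k}(k/l_i)^{2s}\le3^k(k/l_i)^{2s-k}\le(3k/l_i)^s.$$

Suppose that (2) holds and that $r\in B_i$ divides some $d_\nu$. Multiplying (2) by $r$ and reducing modulo $r$ gives
$$\sum_{\nu:\ r\mid d_\nu}\pm\,(d_\nu/r)^{-1}\equiv0\pmod r.\tag{4}$$
This sum must have at least two terms. Hence $\omega_i\le s$ for all $i$, and (3) gives (a).

For (b), the event that $\omega_i\le k$ for all $i\ge2$ has probability at most $\prod_{i\ge2}(3k/l_i)^s$. Now condition on the factors from $B_2,\dots,B_j$ of all the $d_\nu$, and suppose that $\omega_i>k$ for some $i\ge2$. Choose $k$ distinct primes $r\in B_i$ that occur, and for each of them an index $\nu(r)$ with $r\mid d_{\nu(r)}$. These indices are distinct. Condition also on the $B_1$-factors of all the other $d_\nu$.

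The congruence (4) for $r$ now involves just one unknown, the $B_1$-factor of $d_{\nu(r)}$, and determines it modulo $r$. Since $\max B_1<r$, at most one element of $B_1$ is possible. So the conditional probability of (2) is at most $l_1^{-k}$. ∎

From now on $f$, $\xi$ and $g$ are as in Theorem 1. Note that $|g|\le1$.

**Lemma 6.** *Let $d$ run over a set of at most $D$ elements. Let $t_d\in\mathbb R/\mathbb Z$, $|\beta_d|\le1$ and $0<\delta\le1$. Suppose that*
$$\sum_d\mathbf e(ht_d)\ll\delta D\quad\text{and}\quad\sum_d\beta_d\,\mathbf e(ht_d)\ll\delta D$$
*for all integers $1\le|h|\le1/\delta$. Then $\sum_d\beta_d\,g(t_d)\ll\delta^{4/5}D$.*

*Proof.* For weights $w_d\ge0$ and an integer $H\ge1$, the inequalities of Erdős–Turán and Koksma [14, Ch. 2, Theorems 2.5 and 5.1] give
$$\sum_dw_d\,g(t_d)\ll\frac1H\sum_dw_d+\sum_{h\le H}\frac1h\Big|\sum_dw_d\,\mathbf e(ht_d)\Big|.$$
The weighted form follows from the usual one by repeating points, scaling, and continuity.

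Apply this with $H=\lfloor1/\delta\rfloor$ to the three weights $1$, $1+\operatorname{Re}\beta_d$ and $1+\operatorname{Im}\beta_d$. The hypothesis covers both signs of $h$, so each right side is $\ll\delta\log(3/\delta)D\ll\delta^{4/5}D$. Finally, $\beta_d$ is a fixed linear combination of the three weights. ∎

## 3. Parameters, blocks and boxes

Theorem 1 is trivial for bounded $u$. So in Sections 3–5 we assume that $u$ exceeds a sufficiently large absolute constant. Put
$$\lambda=\log T,\qquad L=\log\log T,\qquad\Lambda=\log V=uL\le\lambda .$$
Since $u\le\lambda$, all three quantities are large. Let $A=4000$. We distinguish two ranges and define an integer $k$ in each:

* **Range I:** $u>L^{1/20}$, and $k=\lceil AL\rceil$.
* **Range II:** $u\le L^{1/20}$, and $k=\lceil6AL/\log L\rceil$.

Set
$$y=\Lambda^4,\qquad z=V^{1/(600k)},\qquad Y=\lambda^{4A}.$$
Let $W=1$ in Range I and $W=\log u$ in Range II.

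In Range I we have $\log z\asymp u$ and $\log y\asymp\log u$. In Range II we have $\log z\asymp u\log L$ and $\log y\asymp\log L$. Directly from the definitions, in both ranges,
$$y<z,\qquad y<Y<V^{1/10},\qquad\frac{\log z}{\log y}\le u,\qquad\log u\le k,\tag{5}$$
and
$$W\,\frac{\log y}{\log z}\ll\frac{\log u}{u}.\tag{6}$$

**Blocks.** Cut $(y,z]$ into the intervals $(R,\min(R+\Lambda^3,z)]$, where $R=y,\ y+\Lambda^3,\ y+2\Lambda^3,\dots$ and $R<z$. In each interval, group the primes into disjoint *blocks* of exactly
$$l(R)=\Big\lceil\frac{3k\log z}{\log R}\Big\rceil$$
consecutive primes, leaving fewer than $l(R)$ *leftover* primes. We have
$$k\le l(R)\le\frac{4k\log z}{\log R}\le\Lambda .$$
Hence the product of the primes in one block is at most
$$R^{2l(R)}\le z^{8k}=V^{1/75}.\tag{7}$$

**Boxes.** A *box* is a product set $\mathcal D=B_1\cdots B_j$, where $0\le j\le7$ and $B_1,\dots,B_j$ are distinct blocks in increasing order. For $j=0$ the box is $\{1\}$. Distinct boxes are disjoint.

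Let $R_i$ be the left endpoint of the interval containing $B_i$, and let $l_i=|B_i|$. Put $I=\{1,\dots,j\}$ in Range I and $I=\{2,\dots,j\}$ in Range II. Define
$$\delta=\delta(\mathcal D)=\prod_{i\in I}\Big(\frac{\log R_i}{\log z}\Big)^{1/4}.$$
Then
$$\Lambda^{-2}\le\delta\le1,\qquad\prod_{i\in I}\frac{3k}{l_i}\le\delta^4.\tag{8}$$

**Lemma 7.** *Let $\mathcal D$ be a box with $\delta\le1/3$, and let $\mathcal E_s$ be as in Lemma 5. There is an integer $1\le s\le AL$ such that*
$$\delta^{-2s}\le\lambda^{2A}\qquad\text{and}\qquad\delta^{-2s}\mathcal E_s\le2\lambda^{-A}.$$

*Proof.* Take $s=\lceil AL/(2\log(1/\delta))\rceil$. Then $s\le AL$ and, by (8),
$$\lambda^A\le\delta^{-2s}\le\lambda^A\delta^{-2}\le\lambda^{2A}.$$

In Range I we have $s\le k$. So Lemma 5(a) and (8) give $\mathcal E_s\le\delta^{4s}$.

In Range II, (5) gives $1/\delta\le u^{6/4}\le L^{1/12}$, and therefore $s\ge k$. Also
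$$l_1^k\ge k^k\ge L^{k/2}\ge\lambda^{3A}.$$
So Lemma 5(b) and (8) give $\mathcal E_s\le\lambda^{-3A}+\delta^{4s}$.

In both ranges, multiplying by $\delta^{-2s}$ gives the result. ∎

## 4. Cancellation on almost every dilate of a box

**Proposition 8.** *Let $\mathcal D$ be a box, let $Y\le Q\le V^{1/10}$, and let $V^{4/5}\le X\le N$. Consider the pairs $(m,q)$ with $1\le m\le X$, $q\in(Q,2Q]$ prime, and $(mq,c)=1$. All but $O(QX\lambda^{-3})$ of these pairs satisfy*
$$\sup_{\alpha\in\mathbb R}\Big|\sum_{\substack{d\in\mathcal D\\(d,c)=1}}f(d)\,\mathbf e(\alpha d)\,g(\theta(mqd))\Big|\ll\delta^{4/5}|\mathcal D|.\tag{9}$$

*Proof.* We may assume $\delta\le1/3$, since otherwise (9) is trivial. Write $D=|\mathcal D|$ and $\mathcal D'=\{d\in\mathcal D:(d,c)=1\}$. Throughout, $m$ and $q$ are as in the statement.

*Step 1: a common denominator.* Let $M$ be the product of those primes in $B_1\cup\dots\cup B_j$ that do not divide $c$. Every $d\in\mathcal D'$ divides $M$, and $M\le V^{7/75}\le V^{1/10}$ by (7). We claim that
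$$\theta(mqd)\equiv\frac Md\cdot\frac{x_m+\varepsilon_qZ_m}{q}\pmod1\qquad(d\in\mathcal D').\tag{10}$$
Here $x_m\in[0,1)$ and the integer $Z_m\in[0,T]$ do not depend on $q$ or $d$. The integer $\varepsilon_q$ is coprime to $q$ and does not depend on $m$ or $d$.

In (R), let $Z_m$ and $x_m$ be the integer and fractional parts of $T/(mM)$, and let $\varepsilon_q=1$. Then (10) is an identity. If $Z_m=Z_{m'}$, then $|m-m'|<MX^2/T\le MX/V$.

In (K), let $Z_m\in[0,c)$ be the residue of $a\overline{mM}$ modulo $c$, and let $x_m=Z_m/c$. Choose $\varepsilon_q$ with $c\varepsilon_q\equiv-1\pmod q$. Then $(1+c\varepsilon_q)/q$ is an integer, and it is an inverse of $q$ modulo $c$. Hence
$$a\,\overline{mqd}\equiv\frac Md\,Z_m\,\frac{1+c\varepsilon_q}{q}\pmod c,$$
and dividing by $c$ gives (10). The $Z_m$ are distinct, because $X\le c$.

In both settings, no value is taken by the $Z_m$ more than $\mu$ times, where
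$$\mu=1+MX/V\le2XV^{-4/5}.\tag{11}$$

*Step 2: a finite family of coefficients.* Write $d\in\mathcal D$ as $\prod_{i\le j}(\min B_i+t_i)$, where $\min B_i+t_i\in B_i$ and so $0\le t_i\le\Lambda^3$. For any $\alpha$,
$$\alpha d=\sum_{S\subseteq\{1,\dots,j\}}\alpha_S\prod_{i\in S}t_i$$
with real $\alpha_S$ independent of $d$. There are at most $128$ monomials, and each is an integer of size at most $\Lambda^{21}$. Round each $\alpha_S$ modulo $1$ to a multiple of $1/\lceil\Lambda^{23}\rceil$. This changes $\mathbf e(\alpha d)$ by $O(\Lambda^{-2})$, which is $O(\delta)$.

We obtain a family $\mathcal F$ of $O(\Lambda^{23\cdot128})$ functions $\beta$ on $\mathcal D$, with $|\beta|\le1$, such that every function $d\mapsto f(d)\mathbf e(\alpha d)$ is uniformly within $O(\delta)$ of a member of $\mathcal F$. Add the constant function $1$ to $\mathcal F$. The number of pairs $(\beta,h)$ with
$$\beta\in\mathcal F,\qquad h\in\mathbb Z,\qquad1\le|h|\le1/\delta\tag{12}$$
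is then $O(\lambda^{3000})$. Note that $|h|\le\Lambda^2<q$.

*Step 3: few residue classes are bad.* Fix $x\in[0,1)$. For $(\beta,h)$ as in (12) and $b\in\mathbb Z/q\mathbb Z$, put
$$F_q(b)=\sum_{d\in\mathcal D'}\beta(d)\,\mathbf e\Big(h\,\frac Md\cdot\frac{x+\varepsilon_qb}{q}\Big).$$
Let $s$ be as in Lemma 7. Since $q\nmid h\varepsilon_q$, orthogonality gives
$$\frac1q\sum_{b\bmod q}|F_q(b)|^{2s}\le\#\{\mathbf d\in(\mathcal D')^{2s}:q\mid\Delta(\mathbf d)\},\qquad\Delta(\mathbf d)=\sum_{\nu=1}^s\Big(\frac M{d_\nu}-\frac M{d_{s+\nu}}\Big).$$
At most $\mathcal E_sD^{2s}$ tuples have $\Delta(\mathbf d)=0$. For every other tuple, $0<|\Delta(\mathbf d)|\le sM\le T$, so at most $\lambda$ of the primes $q$ divide $\Delta(\mathbf d)$. Sum over $q$ and use Markov's inequality, Lemma 7 and $Q\ge\lambda^{4A}$. This gives
$$\sum_q\frac1q\,\#\{b:|F_q(b)|>\delta D\}\le\delta^{-2s}(Q\mathcal E_s+\lambda)\le3Q\lambda^{-A}.$$

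Let $E_q(x)$ be the set of $b\bmod q$ such that $|F_q(b)|>\delta D$ for at least one pair $(\beta,h)$ in (12). Summing over these pairs, we get
$$\sum_q|E_q(x)|\ll Q^2\lambda^{3000-A}\le Q^2\lambda^{-7},\tag{13}$$
uniformly in $x$.

*Step 4: few pairs land in a bad class.* Let $K=\lceil V^{1/5}\rceil$ and $x_m'=\lfloor Kx_m\rfloor/K$. Call $(m,q)$ *exceptional* if $Z_m\bmod q\in E_q(x_m')$.

For each of the $K$ possible values $x$ of $x_m'$, let $n_x$ be the number of $m$ with $x_m'=x$. Apply Lemma 4 to the corresponding $Z_m$ and the sets $E_q(x)$. By (13), Cauchy–Schwarz and $\sum_xn_x\le X$, the number of exceptional pairs is
$$\ll Q\lambda^{-7/2}\sum_x\big(n_x\lambda^{1/2}+(Q\mu n_x)^{1/2}\big)\le Q\lambda^{-7/2}\big(X\lambda^{1/2}+(Q\mu KX)^{1/2}\big).$$
By (11), $Q\mu K\ll XV^{-1/2}$. So there are $O(QX\lambda^{-3})$ exceptional pairs.

*Step 5: the other pairs.* Let $(m,q)$ be non-exceptional. Replacing $x_m$ by $x'_m$ in (10) changes $h\theta(mqd)$ by at most
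$$\frac{|h|M}{qK}\le V^{-1/10}\ll\Lambda^{-2}\le\delta .$$
Therefore
$$\sum_{d\in\mathcal D'}\beta(d)\,\mathbf e(h\theta(mqd))\ll\delta D$$
for all $(\beta,h)$ in (12), and in particular for $\beta=1$. By Step 2, the same bound holds for $\beta(d)=f(d)\mathbf e(\alpha d)$, uniformly in $\alpha$. Lemma 6 now gives (9). ∎

## 5. Proof of Theorem 1

Let $\Phi(n)=f(n)\mathbf e(\xi n)g(\theta(n))$ if $(n,c)=1$, and let $\Phi(n)=0$ otherwise. We partition most of $[1,N]$ into dilates of boxes.

### 5.1. Regular integers

Call a positive integer *regular* if

* it has a prime factor in $(Y,V^{1/10}]$, and
* it is not divisible by a leftover prime, by the square of a prime exceeding $y$, or by two primes of the same block.

By (1), the first condition fails for $O(N\log Y/\Lambda)=O(N/u)$ integers $n\le N$. The sum of the reciprocals of the leftover primes is at most
$$\Lambda\sum_R\frac1R\ll\Lambda\Big(\frac1y+\frac{\log z}{\Lambda^3}\Big)\ll\frac1\Lambda .$$
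Squares, and pairs of primes from one block, account for $\ll N\sum_{r>y}\Lambda/r^2\ll N/\Lambda$ integers. So all but $O(N/u)$ integers $n\le N$ are regular.

### 5.2. Cells

Let $n$ be regular, and let $q$ be its largest prime factor not exceeding $V^{1/10}$. Then $q>Y$. Let $r_1<\dots<r_j$ be the seven smallest prime factors of $n/q$ in $(y,z]$, or all of them if there are fewer than seven. They lie in distinct blocks $B_1,\dots,B_j$. Write
$$n=mq\,r_1\cdots r_j,\qquad\mathcal D=B_1\cdots B_j,$$
and call $\{mqd:d\in\mathcal D\}$ the *cell* of $n$.

By regularity, $mq$ has no prime factor in any $B_i$. Blocks consist of consecutive primes. So replacing $r_i$ by another prime of $B_i$ preserves regularity and preserves the order of the prime factors. Every member of the cell is therefore regular and has the same data $m,q,\mathcal D$. Thus the cells partition the regular integers.

The ratio of two members of a cell is at most $(1+\Lambda^3/y)^7=1+O(1/\Lambda)$. Hence only $O(N/\Lambda)$ integers $n\le N$ lie in cells that are not contained in $[1,N]$.

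Consider the cells contained in $[1,N]$ that have a given box $\mathcal D$ and have $q\in(Q,2Q]$, where $Q=2^iY<V^{1/10}$ for some $i\ge0$. They satisfy
$$m\le X:=\frac N{Q\max\mathcal D}.$$
Since $N\ge V$ and $\max\mathcal D\le z^7$, we have $V^{4/5}\le X\le N$. The sum of $\Phi$ over such a cell vanishes if $(mq,c)>1$. Otherwise, since $(mq,d)=1$ for all $d\in\mathcal D$, it equals
$$f(mq)\sum_{\substack{d\in\mathcal D\\(d,c)=1}}f(d)\,\mathbf e(\xi mq\,d)\,g(\theta(mqd)).$$
So Proposition 8 applies. The cells that come from its exceptional pairs contain in total
$$\ll QX\lambda^{-3}|\mathcal D|\le N\lambda^{-3}\sum_{d\in\mathcal D}\frac1d$$
integers. There are $O(\lambda)$ values of $Q$, and the boxes are disjoint subsets of $[1,T]$. So all the exceptional cells together contain $O(N/\lambda)$ integers.

For the remaining cells we use (9). Put
$$\kappa(t)=\Big(\frac{\log t}{\log z}\Big)^{1/5},\qquad w(n)=\prod_{i\in I}\kappa(r_i).$$
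Since $R_i<r_i$, we have $\delta(\mathcal D)^{4/5}\le w(n)$ for each $n$ in a cell with box $\mathcal D$. Altogether,
$$\sum_{n\le N}\Phi(n)\ll\frac Nu+\sum_{\substack{n\le N\\n\text{ regular}}}w(n).\tag{14}$$

### 5.3. The average of the weight

Mertens' estimates, partial summation and (5) give
$$\sum_{r\le t}\frac{\kappa(r)}r\ll\kappa(t)\quad(t\ge2),\qquad\sum_{y<r\le z}\frac1r\ll\log u.\tag{15}$$
The prime $r_1$ carries the weight $\kappa(r_1)$ in Range I and the weight $1$ in Range II. In both ranges, summing its weight against $1/r_1$ therefore gives $O(W)$. Each later prime $r_i$ carries the weight $\kappa(r_i)$.

Write $d=r_1\cdots r_j$. There are three cases. In each of them (1) applies, because $N/(dq)\ge V^{4/5}$.

*Case 1: $j=7$.* Then $n/d$ has no prime factor in $(y,r_7]$. By (1), each $d$ arises from $\ll(N/d)\log y/\log r_7$ integers $n\le N$. Sum over $r_1$, and over $r_2,\dots,r_6<r_7$ using (15). The contribution to (14) is
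$$\ll NW\sum_{r_7\le z}\frac{\kappa(r_7)^6}{r_7}\cdot\frac{\log y}{\log r_7}=NW\,\frac{\log y}{\log z}\sum_{r_7\le z}\frac{\kappa(r_7)}{r_7}\ll NW\,\frac{\log y}{\log z}.$$

*Case 2: $j<7$ and $q>z$.* Then $n/d$ has no prime factor in $(y,z]$. Each $d$ arises from $\ll(N/d)\log y/\log z$ integers. By (15), the contribution is again $\ll NW\log y/\log z$.

*Case 3: $j<7$ and $q\le z$.* Then $n/(dq)$ has no prime factor in $(y,V^{1/10}]$. Each pair $(d,q)$ arises from $\ll(N/(dq))\log y/\Lambda$ integers. By (15), the contribution is
$$\ll NW\,\frac{\log y\,\log u}{\Lambda}\ll NW\,\frac{\log y}{\log z},$$
because $\log u\le k$ and $\Lambda=600k\log z$.

By (6), the right side of (14) is $\ll N(\log u)/u$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

For (1)$\Rightarrow$(2), apply Theorem 1 in setting (K) with $f=1$, $\xi=0$ and $g=\frac12(\mathbf 1_J-|J|)$. The implication (2)$\Rightarrow$(3) follows from Koksma's inequality.

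For (3)$\Rightarrow$(1), it suffices to show that, for each fixed $U\ge1$ and all large primes $p$,
$$\max_{p\nmid a}|S_p(a,N)|\gg_UN\qquad\text{whenever }1\le N\le(\log p)^U.\tag{16}$$

Let $y_0=\frac12\log p$, and let $M_0$ be the least common multiple of the integers up to $y_0$. Then $M_0=p^{1/2+o(1)}$. For large $p$ we have $N\le y_0^{U+1}$. So by Dickman's theorem, $\gg_UN$ integers $n\le N$ have no prime factor exceeding $y_0$.

If such an $n$ does not divide $M_0$, then it is divisible by a prime power $r^\nu>y_0$ with $\nu\ge2$. Since $\sum_r\sum_{\nu\ge2}r^{-\nu}$ converges, this excludes only $o(N)$ integers. Hence $\gg_UN$ integers $n\le N$ divide $M_0$.

Let $H=\lfloor p^{1/4}\rfloor$. The Fejér kernel
$$\mathcal K(t)=\sum_{|h|<H}\Big(1-\frac{|h|}H\Big)\mathbf e(ht)$$
is nonnegative, and it is $\gg H$ for $|t|\le1/(2H)$. If $n\mid M_0$, then $M_0\bar n\equiv M_0/n\pmod p$ and $M_0/(np)\le1/(2H)$. Also $p\nmid hM_0$ for $0<|h|<H$. Therefore
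$$HN\ll_U\sum_{n\le N}\mathcal K(M_0\bar n/p)\le N+H\max_{p\nmid a}|S_p(a,N)|.$$
Since $H\to\infty$, (16) follows. ∎

## 7. Proof of Theorem 3

Apply Theorem 1 in setting (R) with $T=x$, $\xi=0$ and $g=\psi/2$. Let $L=\log\log x$. For $1\le t\le x$ we get
$$G(t):=\sum_{n\le t}f(n)\psi(x/n)\ll t\,\frac{\log(2+u(t))}{1+u(t)},\qquad u(t)=\frac{\log\min(t,x/t)}{L}.$$
By partial summation, treating $t\le\sqrt x$ and $t>\sqrt x$ separately,
$$\sum_{n\le x}\frac{f(n)}n\psi\Big(\frac xn\Big)=\frac{G(x)}x+\int_1^x\frac{G(t)}{t^2}\,dt\ll1+L\int_0^{\log x}\frac{\log(2+u)}{1+u}\,du\ll L^3 .$$
This is the first assertion.

Next, we have
$$\sum_{m\le t}m=\tfrac12\big((t-\psi(t))^2-\tfrac14\big)=\tfrac12t^2-t\psi(t)+O(1).$$
Hence
$$\sum_{dm\le x}f(d)\,m=\frac{x^2}2\sum_{d=1}^\infty\frac{f(d)}{d^2}-x\sum_{d\le x}\frac{f(d)}d\psi\Big(\frac xd\Big)+O(x).$$
Taking $f$ to be the Möbius function gives $E_\varphi(x)\ll xL^3$. Taking $f=1$ gives $E_\sigma(x)\ll xL^3$.

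Finally, by Jacobi's four-square theorem [6, Ch. XX], an integer $n\ge1$ has $8\sigma(n)-32\sigma(n/4)$ representations as a sum of four squares, where $\sigma(n/4)=0$ if $4\nmid n$. Thus
$$P_4(x)=1+8E_\sigma(x)-32E_\sigma(x/4)\ll x(\log\log x)^3 .\qquad∎$$
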